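\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{problem}{Problem}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}

\begin{document}
\title{Sundman's and Birkhoff's Theorems for the $n$-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Sundman proved that three bodies with non-zero angular momentum stay uniformly away from triple collision, and Birkhoff showed that a close enough triple approach forces escape. Birkhoff left the question of escape open for more bodies. We prove both theorems for any number of bodies, any positive masses and any energy, for the homogeneous potentials of degree $-a$ with $0<a<2$. In the Newtonian case with total mass $1$ and smallest mass $m$, the system expands at least linearly, in the past and in the future, if at one instant the square of its angular momentum exceeds a constant times $(1+\log(1/m))\sqrt I$, where $I$ is the moment of inertia. The constant depends only on the dimension of space, and the logarithm is necessary.
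\end{abstract}

\maketitle

\section{Introduction}

In his memoir on the three-body problem \cite{sundman}, Karl Sundman proved the following theorem: \emph{if the angular momentum of three gravitating bodies is not zero, then their moment of inertia has a positive lower bound, valid for all time}. In 1927 George Birkhoff derived it from a stronger statement \cite[Chapter IX]{birkhoff}: \emph{for given masses, energy and non-zero angular momentum, three bodies that come close enough to a triple collision escape to infinity, both in the past and in the future}. So a very close triple approach can occur only once.

Birkhoff ended his book with a discussion of more bodies and of other laws of force. He observed that his argument still makes at least two mutual distances very large, but he left open the question of when they become infinite. A system of four or more bodies might expand, stop, and fall back, perhaps closer to total collision each time.

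The three-body theory has since been refined considerably \cite{laskar, marchal}. Recently Moeckel revisited Birkhoff's argument to obtain planar three-body solutions of negative energy whose potential is large at all times \cite{moeckel}, and Montgomery expects such solutions to exist for more bodies \cite{montgomery}. Less is known for general $n$. Non-zero angular momentum excludes total collision in finite time \cite{wintner}, but this gives no bound that is uniform in time. For non-negative energy the moment of inertia is convex, and there is no difficulty. There are escape criteria of other kinds \cite{khilmi, patnaik}, and Marchal and Saari described the possible final evolutions \cite{ms}. For negative energy and $n\ge4$, however, we know of no earlier proof of either theorem.

The obstacle is the variety of subsystems. A large three-body system of negative energy consists of a tight binary and a distant body, whose motion is nearly Keplerian. With more bodies, clusters can form, break up, trade members and release any amount of energy, as they do in non-collision singularities \cite{xia, xue}. They can also store the angular momentum at scales much smaller than the size of the system.

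We prove five theorems, all valid for any number of bodies, any masses, any dimension $d\ge2$, and potentials of degree $-a$ with $0<a<2$. Theorem 1 provides a measure of size, as close as we wish to the square root of the moment of inertia, that is a supersolution of a radial Kepler equation along every motion. Theorem 2 answers Birkhoff's question. Its condition for escape does not involve the energy, and its lower bound on the speed of expansion is asymptotically sharp. Theorem 3 shows that the potential stays large along every solution that passes near total collision with non-zero angular momentum. Theorem 4 is Sundman's theorem for $n$ bodies, with an explicit bound. Theorem 5 bounds the angular momentum of all non-escaping motions, in particular of the periodic ones, and shows that for equal masses our threshold has the right order in $n$.

Our tool is a convex function that we call the cluster norm. Convex functions that ignore the internal motion of tight clusters come from scattering theory, where they are due to Graf \cite{graf} and Yafaev \cite{yafaev}; see also \cite{dg}. Graf's construction has been applied to $n$-body collisions in \cite{fk, dq}. We change it in two ways. First, we optimise over nested sequences of cluster decompositions, which lets the function detect angular momentum at every scale. Second, we penalise a decomposition by its entropy, as is done in vector quantisation \cite{clg}. This gives the sharp dependence on the number of bodies.

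Section \ref{notations} fixes the notations and formulates the problem. Section \ref{inertia} explains what is missing from the classical inequality for the moment of inertia and proves a comparison lemma. Section \ref{norm} defines the cluster norm, Section \ref{optimal} studies the decompositions that realise it, and Section \ref{evolution} proves Theorem 1. Theorems 2 and 3 are obtained in Section \ref{escape}, Theorem 4 in Section \ref{lower}, and Theorem 5 in Section \ref{final}. Two elementary lemmas are left to the appendices.

\section{Notations and definitions}\label{notations}

We consider $n\ge2$ point masses $m_i>0$, with positions $q_i\in\mathbb R^d$, $d\ge2$, that obey
\begin{equation}\label{newton}
m_i\ddot q_i=\sum_{j\ne i}\frac{m_im_j}{r_{ij}^{a+2}}(q_j-q_i),
\qquad r_{ij}=|q_i-q_j|,\qquad 0<a<2 .
\end{equation}
The Newtonian case is $a=1$. We choose units in which $\sum m_i=1$ and put the centre of mass at the origin. The \emph{configuration space} is
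\[
X=\Big\{x\in(\mathbb R^d)^n:\ \sum m_ix_i=0\Big\},
\qquad \langle x,y\rangle=\sum m_i\,x_i\cdot y_i ,
\]
and $\|\cdot\|$ is the norm of this inner product. For $x,y\in X$ let $L(x,y)=\sum m_i\,x_i\wedge y_i$. We give bivectors their usual Euclidean norm, so that $|L(x,y)|\le\|x\|\,\|y\|$. The \emph{size}, \emph{moment of inertia}, \emph{kinetic energy}, \emph{potential} and \emph{angular momentum} are
\[
R=\|q\|,\quad I=R^2,\quad T=\tfrac12\|\dot q\|^2,\quad
U=\frac1a\sum_{i<j}\frac{m_im_j}{r_{ij}^a},\quad C=L(q,\dot q),
\]
and the \emph{energy} is $H=T-U$. The masses will enter our estimates only through
\[
\Lambda=1+\int_m^1 s^{-a}\,ds,\qquad m=\min m_i .
\]
Thus $\Lambda=1+\log(1/m)$ for $a=1$. For $a<1$ it is bounded independently of the masses, and for $a>1$ it has the order of $m^{1-a}$.

Sundman and Birkhoff continue solutions through binary collisions, so we allow collisions too. A \emph{motion} is a continuous map $q$ from an open interval $J$ to $X$ with the following properties.
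\begin{enumerate}
\item[(M1)] The set of collision instants has measure zero.
\item[(M2)] If $A$ is a set of bodies, then on any open interval during which no body of $A$ meets a body outside $A$, the function $\sum_{i\in A}m_iq_i$ is of class $C^2$, with second derivative
\[
\sum_{i\in A,\ j\notin A}\frac{m_im_j}{r_{ij}^{a+2}}(q_j-q_i).
\]
\item[(M3)] The angular momentum has the same value $C$ at all collision-free instants.
\end{enumerate}
Between collisions a motion solves (\ref{newton}). Every classical solution is a motion, and so is every Newtonian solution continued through isolated binary collisions by regularisation. We do not require the energy to be conserved across collisions.

We formulate Birkhoff's question as follows.

\begin{problem}
Fix $n\ge4$ masses, the energy, and a non-zero angular momentum. Is there an $r>0$ such that every motion with these data that is defined for all time, and has $R(t_0)<r$ at some instant, satisfies $R(t)\to\infty$ as $t\to\pm\infty$?
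\end{problem}

Since $I=\sum_{i<j}m_im_jr_{ij}^2$, the largest mutual distance is at least $R$. By the triangle inequality, at least $n-1$ of the distances are then at least $R/2$. So the problem can equally be read in terms of mutual distances.

Finally, we recall two facts about entropy \cite[Theorem 2.6.3 and Lemma 11.6.1]{ct}. Let $p'$ be a probability vector and $p$ a positive vector with $\sum p_A\le1$. \emph{Gibbs' inequality} states that $\sum p'_A\log(p'_A/p_A)\ge0$. If $p$ is also a probability vector, and $p$ and $p'$ give some set of indices probabilities that differ by $\lambda$, then \emph{Pinsker's inequality} states that this sum is at least $2\lambda^2$.

\section{The classical inequality and a comparison lemma}\label{inertia}

The Lagrange--Jacobi identity reads $R\ddot R+\dot R^2=2T-aU$, and Sundman's inequality reads $\dot R^2+|C|^2/R^2\le2T$. Together they give
\begin{equation}\label{classical}
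\ddot R\ge\frac{|C|^2}{R^3}-\frac{a\mu}{R^{a+1}},
\end{equation}
where $\mu=UR^a$ is the configurational measure. When $\mu$ is constant, the size obeys an autonomous equation, and its behaviour can be read from a one-dimensional effective potential \cite[Section 3]{dfps}. In general $\mu$ becomes arbitrarily large at close encounters, and (\ref{classical}) then says nothing.

We will replace $R$ by a function $\rho$ that satisfies (\ref{classical}) with a constant in place of $\mu$. This function need not be smooth. The next lemma shows that the effective potential still controls it.

\begin{lemma}\label{comparison}
Let $W(r)=\kappa_1r^{-2}-\kappa_2r^{-a}$ with $\kappa_1,\kappa_2>0$. Let $\rho:J\to(0,\infty)$ be continuous, with $\ddot\rho\ge-\frac12W'(\rho)$ in the sense of distributions, and suppose that $W(\rho(t_0))>0$ for some $t_0\in J$. Then there are a number $\rho_1\in(0,\rho(t_0)]$ and a finite instant $t_1$ in the closure of $J$ such that $\rho$ decreases for $t<t_1$, increases for $t>t_1$, and satisfies, for all $t\in J$,
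\begin{align}
\dot\rho_\pm(t)^2+W(\rho(t))&\ge W(\rho_1),\label{comp1}\\
\rho(t)^2&\ge\rho_1^2+W(\rho_1)(t-t_1)^2.\label{comp2}
\end{align}
Here $\dot\rho_\pm$ are the one-sided derivatives.
\end{lemma}

\begin{proof}
The function $r^2W(r)$ is strictly decreasing, so
\begin{equation}\label{W}
W(r)\le\frac{s^2}{r^2}\,W(s)\qquad\text{for } r\ge s,
\end{equation}
and $W'<0$ wherever $W>0$. In particular, if $W$ is positive at some point, then it is positive and decreasing to the left of that point.

By hypothesis $\nu=\ddot\rho+\frac12W'(\rho)$ is a non-negative measure. So $\rho$ is locally the sum of a convex function and a $C^2$ function, and $\dot\rho_-\le\dot\rho_+$. The function $E=\dot\rho^2+W(\rho)$ has locally bounded variation, with
\[
dE=(\dot\rho_++\dot\rho_-)\,d\nu .
\]
Hence $E$ does not decrease on an interval where $\rho$ increases.

Call an instant $s$ \emph{outgoing} if $W(\rho(s))>0$ and $\dot\rho_+(s)\ge0$. We claim that in this case
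\begin{equation}\label{claim}
\dot\rho_\pm(t)>0\quad\text{and}\quad
\dot\rho_\pm(t)^2+W(\rho(t))\ge W(\rho(s))\qquad\text{for all } t>s .
\end{equation}
Since $W'(\rho(s))<0$, we have $\dot\rho_+>0$ just after $s$. Let $(s,s')$ be the largest interval on which $\dot\rho_+>0$. On it $E\ge W(\rho(s))$. If $s'\in J$, then (\ref{W}) gives
\[
\dot\rho_-(s')^2\ge W(\rho(s))-W(\rho(s'))>0 .
\]
So $\dot\rho_+(s')\ge\dot\rho_-(s')>0$, and the interval extends beyond $s'$, a contradiction. Thus $s'$ is the right end of $J$, and (\ref{claim}) follows.

Reversing time if necessary, we may assume that $t_0$ is outgoing. Let $t_1\ge-\infty$ be the infimum of the outgoing instants. By (\ref{claim}), $\rho$ is strictly increasing for $t>t_1$. Let $\rho_1$ be its limit as $t\downarrow t_1$. Since $W(r)\to\infty$ as $r\to0$, the second inequality in (\ref{claim}) shows that $\rho_1>0$ and that (\ref{comp1}) holds for $t>t_1$. By (\ref{W}),
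\[
\dot\rho^2\ge W(\rho_1)\Big(1-\frac{\rho_1^2}{\rho^2}\Big),
\qquad\text{that is,}\qquad
\frac{d}{dt}\sqrt{\rho^2-\rho_1^2}\ge\sqrt{W(\rho_1)}>0 .
\]
Therefore $t_1$ is finite and (\ref{comp2}) holds for $t>t_1$.

If $t_1$ is the left end of $J$, we are done. Otherwise $\rho(t_1)=\rho_1$, and $\dot\rho_-(t_1)\le0$, for else some earlier instant would be outgoing. Then $t_1$ is outgoing for the time-reversed function, and the same argument applies to $t<t_1$.
\end{proof}

\section{The cluster norm}\label{norm}

In this section we define the new measure of size and compare it with $R$.

Let $\alpha$ be a partition of $\{1,\dots,n\}$. For a block $A$ of $\alpha$, or for any set of bodies, write $M_A=\sum_{i\in A}m_i$. Let $\Pi_\alpha$ be the orthogonal projection of $X$ that moves each body to the centre of mass of its block. The \emph{entropy} of $\alpha$ and its \emph{dispersion} at a configuration $x$ are
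\[
S(\alpha)=-\sum_{A\in\alpha}M_A\log M_A,\qquad
D(\alpha)=\|x-\Pi_\alpha x\|^2=\|x\|^2-\|\Pi_\alpha x\|^2 .
\]
Refining a partition does not decrease its entropy. We will use the following estimate, proved in Appendix \ref{appgrid}. If $\beta$ is obtained by cutting the blocks of $\alpha$ with the standard grid of half-open cubes of side $\varepsilon$, according to the positions $x_i$, then
\begin{equation}\label{grid}
D(\beta)\le d\varepsilon^2,\qquad
S(\beta)\le S(\alpha)+2d+\frac{\sqrt{d\,D(\alpha)}}{\varepsilon}.
\end{equation}

Fix $\delta\in(0,1)$ and put
\[
\theta=2^{-1-a/2},\qquad w_k=(1-\theta)\theta^k,\qquad
\gamma=\sum_{k\ge1}2^{-k(2-a)/4}.
\]
Notice that $\theta<1/2$ and $\sum_{l\ge k}w_l=\theta^k$. Choose $h\in(0,1)$, depending only on $a$ and $\delta$, such that
\begin{equation}\label{h}
(1-h)^4\ge(1-\delta)(1+6\gamma h)^2,
\end{equation}
and let $\eta=h/\sqrt d$. Observe that $h\le\delta$.

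A \emph{hierarchy} is a sequence $\cA=(\alpha_k)_{k\ge0}$ of partitions in which each $\alpha_{k+1}$ refines $\alpha_k$ or equals it. We associate with it the semi-definite form and the number
\[
Q_\cA(x,y)=\sum_{k\ge0}w_k\langle\Pi_{\alpha_k}x,\Pi_{\alpha_k}y\rangle,
\qquad
P_\cA=1+\eta^2\sum_{k\ge0}w_k4^{-k}S(\alpha_k),
\]
and we write $Q_\cA(x)=Q_\cA(x,x)$. The \emph{cluster norm} is defined by
\begin{equation}\label{defrho}
\rho(x)^2=\max_{\cA}\frac{Q_\cA(x)}{P_\cA}.
\end{equation}
The maximum exists because the hierarchies form a compact subset of a product of finite sets, and both series converge uniformly in $\cA$.

\begin{lemma}\label{equivalence}
The function $\rho$ is a norm on $X$, and $(1-h)\|x\|\le\rho(x)\le\|x\|$.
\end{lemma}

\begin{proof}
As a maximum of seminorms, $\rho$ is a seminorm. The upper bound follows from $Q_\cA(x)\le\|x\|^2$ and $P_\cA\ge1$.

For $x\ne0$, let $\beta_k$ be obtained by cutting the one-block partition with the grid of side $\eta2^{-k}\|x\|$. The grids are nested, so $\cB=(\beta_k)$ is a hierarchy. By (\ref{grid}),
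\[
D(\beta_k)\le h^2\|x\|^2,\qquad S(\beta_k)\le2d+\sqrt d\,2^k/\eta .
\]
Hence $Q_\cB(x)\ge(1-h^2)\|x\|^2$ and $P_\cB\le1+h+2h^2$. It remains to note that $1-h^2\ge(1-h)^2(1+h+2h^2)$.
\end{proof}

\section{Optimal hierarchies}\label{optimal}

Throughout this section we fix a configuration $x\ne0$, which may have collisions, and a hierarchy $\cA$ that attains the maximum in (\ref{defrho}). We write $\rho=\rho(x)$, $Q=Q_\cA$, $P=P_\cA$, $\Pi_k=\Pi_{\alpha_k}$, $r_{ij}=|x_i-x_j|$, and
\[
\varepsilon_k=\eta\,2^{-k}\rho .
\]
For every hierarchy $\cB=(\beta_k)$ we have $Q_\cB(x)-\rho^2P_\cB\le0$, with equality for $\cB=\cA$. In other words, $\cA$ minimises the \emph{cost}
\begin{equation}\label{cost}
\sum_{k\ge0}w_k\big(D(\beta_k)+\varepsilon_k^2S(\beta_k)\big).
\end{equation}
We will deduce that the blocks of $\alpha_k$ have mean radius at most of order $\varepsilon_k$, and that little mass lies near the boundaries between them. The first property controls the angular momentum, and the second controls the forces.

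\begin{lemma}\label{small}
For every $k\ge0$ we have $D(\alpha_k)\le9d\varepsilon_k^2$.
\end{lemma}

\begin{proof}
Let $\beta_l=\alpha_l$ for $l<k$. For $l\ge k$, obtain $\beta_l$ by cutting $\alpha_k$ with the grid of side $\varepsilon_l$. Compare the costs of the two hierarchies, using (\ref{grid}) and the fact that $S(\alpha_l)\ge S(\alpha_k)$ for $l\ge k$. We obtain
\[
w_kD(\alpha_k)\le\sum_{l\ge k}w_lD(\alpha_l)
\le\sum_{l\ge k}w_l\Big(3d\varepsilon_l^2+\varepsilon_l\sqrt{d\,D(\alpha_k)}\Big).
\]
Since $\theta<1/2$, the number $u=\sqrt{D(\alpha_k)/d}\,/\varepsilon_k$ satisfies $u^2\le\frac{24}{7}+\frac43u$. So $u\le3$.
\end{proof}

The sequence $\alpha_k$ is eventually equal to a partition $\alpha_\infty$. By Lemma \ref{small} we have $D(\alpha_\infty)=0$. Thus $\Pi_kx=x$ for large $k$, and all the bodies of a block of $\alpha_\infty$ occupy the same point.

\begin{lemma}\label{spin}
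For every $u\in X$,
\[
\frac{Q(u)}{P}\ge(1-\delta)\frac{|L(x,u)|^2}{\rho^2}.
\]
\end{lemma}

\begin{proof}
If $y$ is constant on the blocks of $\alpha_k$, then $L(y,u)=L(y,\Pi_ku)$. Since the partitions are nested,
\[
L(x,u)=L(\Pi_0x,\Pi_0u)+\sum_{k\ge1}L\big((\Pi_k-\Pi_{k-1})x,\Pi_ku\big).
\]
By Lemma \ref{small},
\[
\|(\Pi_k-\Pi_{k-1})x\|\le\|x-\Pi_{k-1}x\|\le6h\rho\,2^{-k}.
\]
The norm $\|\Pi_lu\|$ does not decrease with $l$, so $Q(u)\ge\theta^k\|\Pi_ku\|^2$. As $2^{-k}\theta^{-k/2}=2^{-k(2-a)/4}$, we find
\[
|L(x,u)|\le\big(\|x\|+6\gamma h\rho\big)\sqrt{Q(u)}
\le\frac{1+6\gamma h}{1-h}\,\rho\sqrt{Q(u)} .
\]
Moreover $P=Q(x)/\rho^2\le(1-h)^{-2}$ by Lemma \ref{equivalence}. The result now follows from (\ref{h}).
\end{proof}

For the next two lemmas we fix a level $k\ge0$. Write $i\sim j$ if $i$ and $j$ lie in the same block of $\alpha_{k-1}$, where $\alpha_{-1}$ is the one-block partition. Let $\cP_k$ be the set of pairs $\{i,j\}$ such that $i\sim j$ but $i$ and $j$ lie in different blocks of $\alpha_k$. Put
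\[
z=\theta^{-k}\sum_{l\ge k}w_l\Pi_lx\in X .
\]
A \emph{relabelling} is any map $\sigma$ of $\{1,\dots,n\}$ into itself, not necessarily injective, with $\sigma(i)\sim i$ for all $i$. Its \emph{divergence} at level $l$ is
\[
\Delta_l(\sigma)=\sum_{A\in\alpha_l}M_{\sigma^{-1}(A)}
\log\frac{M_{\sigma^{-1}(A)}}{M_A},
\]
which is non-negative by Gibbs' inequality.

\begin{lemma}\label{variation}
For every relabelling $\sigma$ and every $\xi\in\mathbb R^d$,
\begin{equation}\label{var}
\frac{\varepsilon_k^2}{2}\Delta_k(\sigma)
+2\sum_im_i\Big(\xi\cdot(z_{\sigma(i)}-z_i)
-r_{i\sigma(i)}\,|z_{\sigma(i)}-z_i|\Big)\le|\xi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $c_{l,j}$ and $M_{l,j}$ be the centre of mass and the mass of the block of $\alpha_l$ that contains $j$. For $y\in\mathbb R^d$ define
\[
f_j(y)=\theta^{-k}\sum_{l\ge k}w_l\big(|y-c_{l,j}|^2-\varepsilon_l^2\log M_{l,j}\big)
=|y|^2-2y\cdot z_j+b_j,
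\]
where $b_j$ does not depend on $y$. Then $\theta^k\sum m_if_i(x_i)$ is the part of the cost of $\cA$ that comes from the levels $l\ge k$.

Let $\beta_l=\alpha_l$ for $l<k$. For $l\ge k$, let the blocks of $\beta_l$ be the non-empty sets $\sigma^{-1}(A)$ with $A\in\alpha_l$. Since $\sigma(i)\sim i$, the partition $\beta_k$ refines $\alpha_{k-1}$, so $(\beta_l)$ is a hierarchy. The centre of mass of a block minimises the mean squared distance to its bodies. Therefore, for $l\ge k$,
\[
D(\beta_l)\le\sum_im_i\,|x_i+\xi-c_{l,\sigma(i)}|^2,\qquad
S(\beta_l)=-\sum_im_i\log M_{l,\sigma(i)}-\Delta_l(\sigma).
\]
We compare the costs, discard the divergences with $l>k$, and use $\theta^{-k}w_k\ge1/2$. This gives
\begin{equation}\label{star}
\sum_im_if_i(x_i)+\frac{\varepsilon_k^2}{2}\Delta_k(\sigma)
\le\sum_im_if_{\sigma(i)}(x_i+\xi).
\end{equation}

Apply (\ref{star}) with $\xi=0$ to the relabelling that sends $j$ to $i$ and fixes all other indices. We obtain $f_j(x_j)\le f_i(x_j)$ whenever $i\sim j$. The function $f_j-f_i$ is affine, with gradient $-2(z_j-z_i)$. Hence
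\[
f_j(x_i+\xi)-f_i(x_i+\xi)\le-2(x_i+\xi-x_j)\cdot(z_j-z_i)
\le-2\xi\cdot(z_j-z_i)+2r_{ij}|z_j-z_i| .
\]
Since $\sum m_ix_i=\sum m_iz_i=0$, we also have
\[
\sum_im_if_i(x_i+\xi)=\sum_im_if_i(x_i)+|\xi|^2 .
\]
Inserting the last two relations in (\ref{star}), with $j=\sigma(i)$, proves (\ref{var}).
\end{proof}

For $r>0$ let
\[
\omega_i(r)=\max\{|z_j-z_i|:\ j\sim i,\ r_{ij}\le r\},
\]
and let $\Gamma(r)$ be the set of bodies $i$ that belong to a pair $\{i,j\}\in\cP_k$ with $r_{ij}\le r$.

\begin{lemma}\label{boundary}
For every $r>0$,
\[
\sum_im_i\omega_i(r)\le4d^2r
\qquad\text{and}\qquad
M_{\Gamma(r)}\le\frac{12\,d\,r}{\varepsilon_k}.
\]
\end{lemma}

\begin{proof}
For each $i$ choose an index $j(i)$ that realises $\omega_i(r)$. Let $e$ be one of the $2d$ signed coordinate unit vectors, and let $N_e$ be the set of those $i$ for which
\[
e\cdot(z_{j(i)}-z_i)\ge\omega_i(r)/\sqrt d .
\]
Take $\sigma(i)=j(i)$ on $N_e$ and $\sigma(i)=i$ elsewhere, and take $\xi=2\sqrt d\,re$. Then (\ref{var}) gives $2r\sum_{i\in N_e}m_i\omega_i(r)\le4dr^2$. Every $i$ lies in some $N_e$, so summing over $e$ proves the first inequality.

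For each $i\in\Gamma(r)$ choose $j'(i)$ with $\{i,j'(i)\}\in\cP_k$ and $r_{ij'(i)}\le r$. Colour the blocks of $\alpha_k$ red or blue, independently and with equal probabilities. Let $N$ be the set of $i\in\Gamma(r)$ such that $i$ is in a red block and $j'(i)$ is in a blue one. The expected mass of $N$ is $M_{\Gamma(r)}/4$, so we can fix a colouring with $M_N\ge M_{\Gamma(r)}/4$.

Take $\sigma(i)=j'(i)$ on $N$ and $\sigma(i)=i$ elsewhere. This relabelling lowers the total mass of the red blocks by exactly $M_N$, so $\Delta_k(\sigma)\ge2M_N^2$ by Pinsker's inequality. Now (\ref{var}) with $\xi=0$ and the first inequality give
\[
\varepsilon_k^2M_N^2\le2r\sum_im_i\omega_i(r)\le8d^2r^2 .
\]
Since $4\sqrt8<12$, the second inequality follows.
\end{proof}

We can now estimate the forces. Put $Z=\sum_{l\ge0}w_l\Pi_lx$, so that $Q(x,y)=\langle Z,y\rangle$ for all $y\in X$. Let $\cP$ be the set of pairs of bodies that lie in different blocks of $\alpha_\infty$. It is the disjoint union of the sets $\cP_k$.

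\begin{lemma}\label{force}
Every pair in $\cP$ has $r_{ij}>0$, and
\[
\sum_{\{i,j\}\in\cP}m_im_j\frac{|Z_i-Z_j|}{r_{ij}^{a+1}}\le\frac{K\Lambda}{\rho^a},
\qquad\text{where}\quad
K=\frac{2d^2(a+1)^2(12d/\eta)^a}{a\,(1-2^{a/2-1})}.
\]
\end{lemma}

\begin{proof}
Fix $k$ and put $\ell=\varepsilon_k/(12d)$. By Lemma \ref{boundary}, $M_{\Gamma(r)}\le\min\{1,r/\ell\}$. A non-empty set of bodies has mass at least $m$, so $\Gamma(r)$ is empty for $r<m\ell$. This proves the first statement.

Let $\Phi(r)$ be the sum of $m_im_j|z_i-z_j|$ over the pairs in $\cP_k$ with $r_{ij}\le r$. Both bodies of such a pair belong to $\Gamma(r)$. Hence
\[
\Phi(r)\le\frac12M_{\Gamma(r)}\sum_im_i\omega_i(r)\le2d^2r\min\{1,r/\ell\},
\]
and $\Phi(r)=0$ for $r<m\ell$. Consequently
\[
\begin{split}
\sum_{\{i,j\}\in\cP_k}m_im_j\frac{|z_i-z_j|}{r_{ij}^{a+1}}
&=(a+1)\int_0^\infty\frac{\Phi(r)}{r^{a+2}}\,dr\\
&\le\frac{2d^2(a+1)}{\ell^a}\Big(\int_m^1s^{-a}\,ds+\frac1a\Big)
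\le\frac{2d^2(a+1)^2}{a}\,\frac{\Lambda}{\ell^a}.
\end{split}
\]
A pair in $\cP_k$ shares its block at every level below $k$, so $Z_i-Z_j=\theta^k(z_i-z_j)$. Finally,
\[
\theta^k\ell^{-a}=\Big(\frac{12d}{\eta\rho}\Big)^a\,2^{k(a/2-1)},
\]
and summing over $k$ completes the proof.
\end{proof}

The choice of $\theta$ is dictated by the two geometric series just used. Lemma \ref{spin} needs $\theta>2^{-2}$, and Lemma \ref{force} needs $\theta<2^{-a}$. These requirements are compatible exactly when $a<2$.

\section{Evolution of the cluster norm}\label{evolution}

In this section we prove the inequality that replaces (\ref{classical}). Along a motion we write $\rho(t)$ for $\rho(q(t))$.

\begin{theorem}\label{kepler}
Let $0<a<2$, $d\ge2$ and $0<\delta<1$. There is a constant $K=K(a,d,\delta)$ with the following property. For any number of bodies and any masses, there is a norm $\rho$ on $X$, with $(1-\delta)\|x\|\le\rho(x)\le\|x\|$, such that every motion free of total collisions satisfies
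\begin{equation}\label{main}
\ddot\rho\ge(1-\delta)\frac{|C|^2}{\rho^3}-\frac{K\Lambda}{\rho^{a+1}}
\end{equation}
in the sense of distributions. Moreover, at every collision-free instant,
\begin{equation}\label{sundman}
\dot\rho_\pm^{\,2}+(1-\delta)\frac{|C|^2}{\rho^2}\le2T .
\end{equation}
\end{theorem}

\begin{proof}
We take the cluster norm and the constant of Lemma \ref{force}. The comparison with $\|x\|$ is Lemma \ref{equivalence}.

Fix $t_0\in J$, put $x=q(t_0)$, and choose an optimal hierarchy for $x$. Keeping this hierarchy fixed, define
\[
y(t)=\Pi_{\alpha_\infty}q(t),\qquad
\varphi(t)=\sqrt{Q(q(t))/P}=\sqrt{Q(y(t))/P}.
\]
Then $y(t_0)=x$ and $\varphi(t)\le\rho(t)$, with equality at $t_0$. By Lemma \ref{force}, bodies in different blocks of $\alpha_\infty$ do not meet near $t_0$. So, by (M2), $y$ and $\varphi$ are of class $C^2$ near $t_0$.

Let $v=\dot y(t_0)$. As in Saari's decomposition \cite{saari}, but relative to the form $Q$, we remove the dilational part of the velocity and put
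\[
u=v-\frac{Q(x,v)}{Q(x)}\,x .
\]
Differentiating $P\varphi^2=Q(y)$ twice, we obtain at $t_0$
\begin{equation}\label{phi}
\dot\varphi^2+\frac{Q(u)}{P}=\frac{Q(v)}{P},\qquad
\rho\,\ddot\varphi=\frac{Q(u)}{P}+\frac{\langle Z,\ddot y\rangle}{P}.
\end{equation}
The vector $Z$ is constant on the blocks of $\alpha_\infty$. Hence (M2) and Lemma \ref{force} give
\[
\langle Z,\ddot y\rangle
=-\sum_{\{i,j\}\in\cP}m_im_j\frac{(Z_i-Z_j)\cdot(x_i-x_j)}{r_{ij}^{a+2}}
\ge-\frac{K\Lambda}{\rho^a}.
\]
Since $P\ge1$ and $Q(u)\ge0$, it follows that
\begin{equation}\label{always}
\ddot\varphi(t_0)\ge-\frac{K\Lambda}{\rho^{a+1}}.
\end{equation}
If $t_0$ is collision-free, the blocks of $\alpha_\infty$ are single bodies. Then $y=q$ and $L(x,u)=L(x,v)=C$, and Lemma \ref{spin} improves (\ref{always}) to
\begin{equation}\label{free}
\ddot\varphi(t_0)\ge(1-\delta)\frac{|C|^2}{\rho^3}-\frac{K\Lambda}{\rho^{a+1}}.
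\end{equation}

We now apply Lemma \ref{support} of Appendix \ref{appsupport} twice. By (\ref{always}), $\ddot\rho+K\Lambda\rho^{-a-1}$ is a non-negative measure on $J$. By (\ref{free}), this measure is at least $(1-\delta)|C|^2\rho^{-3}\,dt$ on the open set of collision-free instants. The complement of that set has Lebesgue measure zero, so (\ref{main}) holds on all of $J$.

At a collision-free instant where $\rho$ is differentiable we have $\dot\rho=\dot\varphi$. There (\ref{sundman}) follows from the first identity in (\ref{phi}), Lemma \ref{spin}, and $Q(v)/P\le\|v\|^2=2T$. Since $\rho$ is locally the sum of a convex function and a $C^2$ function, its one-sided derivatives are limits of derivatives at such instants. So (\ref{sundman}) holds at every collision-free instant.
\end{proof}

For $C\ne0$, inequality (\ref{main}) is the hypothesis of Lemma \ref{comparison} with
\begin{equation}\label{defW}
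W(r)=(1-\delta)\frac{|C|^2}{r^2}-\frac{2K\Lambda}{a\,r^a}.
\end{equation}
From now on $W$ denotes this function.

The restriction on total collisions in Theorem \ref{kepler} is automatically satisfied when $C\ne0$. Indeed, consider a maximal open subinterval of $J$ on which $q\ne0$. On it, either $W(\rho)\le0$ throughout, or Lemma \ref{comparison} applies. In both cases $\rho$ has a positive lower bound there, so by continuity the subinterval is all of $J$.

\section{Birkhoff's theorem for $n$ bodies}\label{escape}

We can now solve the problem stated in Section \ref{notations}.

\begin{theorem}\label{birkhoff}
Let $0<a<2$ and $0<\delta<1$, and let $K=K(a,d,\delta)$ be the constant of Theorem \ref{kepler}. Suppose that a motion of $n$ bodies has, at some instant, a size $R_0>0$ for which
\begin{equation}\label{hyp}
V^2:=(1-\delta)\frac{|C|^2}{R_0^2}-\frac{2K\Lambda}{a\,R_0^a}>0 .
\end{equation}
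Then there are an instant $t_1$ and a number $\rho_1>0$ such that
\begin{equation}\label{growth}
I(t)\ge\rho_1^2+V^2(t-t_1)^2\qquad\text{for all } t\in J,
\end{equation}
and the cluster norm decreases before $t_1$ and increases after $t_1$. In particular, if the motion is defined for all time, then $R(t)\to\infty$ at least linearly as $t\to\pm\infty$.
\end{theorem}

\begin{proof}
Condition (\ref{hyp}) implies that $C\ne0$ and says that $W(R_0)=V^2>0$. Let $t_0$ be the instant at which $R=R_0$. Since $\rho(t_0)\le R_0$, we have $W(\rho(t_0))>0$, and Lemma \ref{comparison} applies. As $\rho_1\le R_0$, we also have $W(\rho_1)\ge V^2$. So (\ref{growth}) follows from (\ref{comp2}) and $I\ge\rho^2$.
\end{proof}

Taking $\delta=1/2$ and putting
\[
K_1=K_1(a,d)=\frac4a\,K(a,d,1/2),
\]
we see that the motion escapes as soon as
\begin{equation}\label{simple}
|C|^2>K_1\Lambda R^{2-a}
\end{equation}
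at one instant. The answer to Birkhoff's question is therefore positive, with a radius $r$ that does not depend on the energy. In the Newtonian case, with total mass $M$ and gravitational constant $G$ restored, condition (\ref{simple}) reads
\[
|C|^2>K_1\,GM^3\Big(1+\log\frac{M}{m}\Big)\sqrt{\frac{I}{M}}.
\]

Theorem \ref{birkhoff} also describes classical solutions that are not defined for all time. By monotonicity, $\rho$ has a limit in $(0,\infty]$ at each end of the maximal interval. In the Newtonian case, von Zeipel's theorem states that a singularity at which $I$ stays bounded is a collision \cite{mcgehee}. Thus, in each direction of time, a Newtonian solution satisfying (\ref{hyp}) either ends in a partial collision or has $R\to\infty$.

The next result shows that the high speeds reached during a close approach are never lost. It extends to $n$ bodies the property that Moeckel obtained for a family of planar three-body solutions \cite{moeckel}.

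\begin{theorem}\label{potential}
Under the hypotheses of Theorem \ref{birkhoff}, we have $2T\ge V^2$ at every collision-free instant. Consequently, given the masses, the energy, a non-zero angular momentum and a number $U_0$, there is an $r>0$ such that every solution with these data that enters the region $R<r$ satisfies $U\ge U_0$ throughout its interval of existence.
\end{theorem}

\begin{proof}
By (\ref{sundman}), (\ref{defW}) and (\ref{comp1}),
\begin{equation}\label{chain}
2T\ge\dot\rho_+^{\,2}+W(\rho)\ge W(\rho_1)\ge V^2 .
\end{equation}
Hence $U=T-H\ge V^2/2-H$. For fixed $C\ne0$, we have $V^2\to\infty$ as $R_0\to0$.
\end{proof}

\section{Sundman's theorem for $n$ bodies}\label{lower}

We next bound the moment of inertia from below in terms of the data at a single instant. No smallness assumption is needed here.

\begin{theorem}\label{sundmanthm}
Let $0<a<2$. Consider a motion of $n$ bodies with $C\ne0$, and let $T_0$ be its kinetic energy at any collision-free instant. Then, for all $t\in J$,
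\[
I(t)\ge\min\left\{\Big(\frac{|C|^2}{2K_1\Lambda}\Big)^{2/(2-a)},\ \frac{|C|^2}{8T_0}\right\}>0 .
\]
\end{theorem}

\begin{proof}
Take $\delta=1/2$, so that $W(r)=\frac12\big(|C|^2r^{-2}-K_1\Lambda r^{-a}\big)$. If $\rho(t)^{2-a}\ge|C|^2/(2K_1\Lambda)$ for all $t$, there is nothing to prove.

Otherwise $W(\rho)>0$ at some instant, and Lemma \ref{comparison} yields a lower bound $\rho_1$ for $\rho$ with $\rho_1^{2-a}<|C|^2/(2K_1\Lambda)$. The first two inequalities in (\ref{chain}) then give
\[
2T_0\ge W(\rho_1)\ge\frac{|C|^2}{4\rho_1^2}.
\]
Therefore $I(t)\ge\rho_1^2\ge|C|^2/(8T_0)$ for all $t$.
\end{proof}

Both hypotheses are needed. Homothetic solutions, which have $C=0$, reach total collision, and for $a\ge2$ two bodies can collide with non-zero angular momentum.

\section{Non-escaping motions and optimality}\label{final}

Call a motion \emph{non-escaping} if, in at least one direction of time, it is defined up to infinity and satisfies $\liminf R(t)/|t|=0$. Periodic, bounded and completely parabolic solutions are non-escaping, and so are those that return to a bounded region at arbitrarily late times.

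\begin{theorem}\label{sharp}
Let $0<a<2$. Every non-escaping motion satisfies
\[
|C|^2\le K_1\Lambda\,R(t)^{2-a}\qquad\text{for all } t\in J .
\]
Conversely, for every $n\ge2$ there is a periodic solution of $n$ equal masses with
\[
|C|^2\ge\frac{\Lambda}{6(2\pi)^a}\,R(t)^{2-a}\qquad\text{for all } t .
\]
In particular, for $n$ equal masses in the Newtonian case, the supremum of $|C|^2/R$ over all non-escaping motions has the exact order $\log n$.
\end{theorem}

\begin{proof}
If (\ref{simple}) held at some instant, then (\ref{growth}) would show that the motion is not non-escaping. This proves the first statement.

For the second, place $n$ masses $1/n$ at the vertices of a regular polygon inscribed in the unit circle, and let it rotate uniformly with angular velocity $\Omega$. This is a solution when
\[
\Omega^2=\frac1{2n}\sum_{j=1}^{n-1}\Big(2\sin\frac{\pi j}{n}\Big)^{-a}.
\]
It has $R=1$ and $|C|=\Omega$. Since $\sin s\le s$,
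\[
\Omega^2\ge\frac1{2n}\sum_{j=1}^{n-1}\Big(\frac{2\pi j}{n}\Big)^{-a}
\ge\frac1{2(2\pi)^a}\int_{1/n}^1s^{-a}\,ds .
\]
The last integral is at least $1/2$, so it is at least $\Lambda/3$.
\end{proof}

The speed in Theorem \ref{birkhoff} is also optimal to leading order, for every choice of masses. Take a planar central configuration, with configurational measure $\mu$, and an associated homographic solution of positive energy and least size $R_0$. Then
\[
\lim_{t\to\infty}\frac{I(t)}{t^2}=2H=\frac{|C|^2}{R_0^2}-\frac{2\mu}{R_0^a}.
\]
Letting $R_0\to0$ with $C$ fixed shows that the factor $1-\delta$ in (\ref{hyp}) cannot be replaced by any number larger than $1$.

Apart from the statement about $U$ in Theorem \ref{potential} and the examples of optimality, we never used the energy integral or the exact form of the attraction. The same estimates therefore hold for any continuous central pair forces that obey the law of action and reaction and have magnitude at most $m_im_jr_{ij}^{-a-1}$. Such forces may be repulsive and may depend on time.

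\appendix

\section{Cutting a partition with a grid}\label{appgrid}

Here we prove (\ref{grid}). Each block of $\beta$ lies in a cube of diameter $\varepsilon\sqrt d$, which gives the bound on $D(\beta)$.

Index the cubes by $\mathbb Z^d$. For a block $B$ of $\beta$ contained in a block $A$ of $\alpha$, let $\nu_B\in\mathbb Z^d$ be the index of the cube of $B$ minus the index of the cube that contains the centre of mass of $A$. Different blocks $B\subset A$ have different vectors $\nu_B$. The weights $p(\nu)=3^{-d}2^{-|\nu|_1}$ sum to $1$ over $\mathbb Z^d$. Gibbs' inequality, applied inside each $A$, yields
\[
S(\beta)-S(\alpha)=-\sum_{A}\sum_{B\subset A}M_B\log\frac{M_B}{M_A}
\le-\sum_BM_B\log p(\nu_B)
=d\log3+\log2\sum_BM_B|\nu_B|_1 .
\]
For every $i\in B$ we have $|\nu_B|_1\le d+\sqrt d\,|x_i-(\Pi_\alpha x)_i|/\varepsilon$. By the Cauchy--Schwarz inequality,
\[
\sum_BM_B|\nu_B|_1\le d+\frac{\sqrt{d\,D(\alpha)}}{\varepsilon}.
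\]
Since $\log6<2$ and $\log2<1$, the bound on $S(\beta)$ follows.

\section{Functions with lower supports}\label{appsupport}

The following standard fact was used in the proof of Theorem \ref{kepler}.

\begin{lemma}\label{support}
Let $f$ and $g$ be continuous on an open interval. Suppose that near each point $t_0$ there is a $C^2$ function $\varphi\le f$ with $\varphi(t_0)=f(t_0)$ and $\ddot\varphi(t_0)\ge g(t_0)$. Then $\ddot f\ge g$ in the sense of distributions.
\end{lemma}

\begin{proof}
Let $\ddot F=g$, and let $\epsilon>0$. If $\psi$ is affine, then $f-F+\epsilon t^2-\psi$ has no local maximum. Indeed, at such a point $\varphi-F+\epsilon t^2-\psi$ would have a local maximum too, although its second derivative there is at least $2\epsilon$. Hence $f-F+\epsilon t^2$ lies below its chords, so it is convex. Letting $\epsilon\to0$ shows that $f-F$ is convex.
\end{proof}

\end{document}
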